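\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Fact}{Fact}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\newtheorem{Ex}{Example}

\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\bu}{\bullet}
\newcommand{\Ce}{{\mathbb C}}
\newcommand{\Zet}{{\mathbb Z}}
\newcommand{\mult}{{{\mathbb C}^*}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\D}{{\mathfrak D}}
\newcommand{\M}{{\mathfrak M}}
\newcommand{\DD}{{\mathbb D}}
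\newcommand{\Fl}{{\mathcal F}\ell}
\newcommand{\nildat}{{\bf O}}
\newcommand{\ex}{{\textstyle\bigwedge}}
\newcommand{\tw}[1]{\langle #1\rangle}
\newcommand{\tbox}{\mathbin{\tilde\boxtimes}}

\title[Clifford modules on the nilpotent cone]{Clifford modules on the
nilpotent cone and Koszul tilting bundles on quiver varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In \cite{B1} perverse coherent sheaves on the nilpotent cone of a group $G$
were used to construct the Lusztig--Vogan bijection. We consider perverse
coherent modules over the sheaf of Clifford algebras attached to a
representation of $G$, and show that the irreducible ones are pure. As a
consequence we obtain an explicit tilting bundle with a Koszul endomorphism
algebra on every Nakajima quiver variety. Its summands are indexed by certain
pairs consisting of a nilpotent orbit and an irreducible representation of
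the centralizer, and they form a canonical basis in equivariant $K$-theory.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a connected complex reductive group, $\g$ its Lie algebra, and
$\N\subset\g$ the nilpotent cone. We fix a finite dimensional representation
$U$ of $G$, set $M=U\oplus U^*$, and let $\mu:M\to\g^*$ be the moment map.
Suppose that $\theta$ is a generic character of $G$ (see section \ref{tilt}),
and that $G$ acts freely on the $\theta$-semistable part of $\mu^{-1}(0)$. Then
$$X=\mu^{-1}(0)^{ss}/G$$
is a smooth symplectic variety, on which $\mult$ acts by dilations. The
principal examples are the quiver varieties of Nakajima \cite{N}; the quiver
is arbitrary, and may have loops.

A vector bundle $\E$ on $X$ is called tilting if it has no higher
self-extensions and generates the derived category. Kaledin \cite{K}
constructed tilting bundles on symplectic resolutions by quantization in
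positive characteristic. It is expected that $\E$ can be chosen so that the
graded algebra $\End(\E)$ is Koszul, and the summands of $\E$ form a canonical
basis of $K^\mult(X)$; see \cite{Hi}, and \cite{L}, \cite{VV} for canonical
bases in the case of Dynkin quivers.

Such a bundle is known to exist on the Springer resolution and its Slodowy
slices \cite{BM}, on hypertoric varieties \cite{MW}, \cite{SV2}, and on
resolved Coulomb branches \cite{W}. The last class contains the quiver
varieties of finite and affine type $A$. To my knowledge the question was
open for a general quiver. In this paper we construct such a bundle on every
$X$ as above (Theorem \ref{main}).

\medskip

Here is an outline of the construction. Let $\nildat$ be the set of pairs
$(O,L)$, where $O\subset\N$ is an orbit, and $L$ is an irreducible
representation of the centralizer of a point of $O$. This set indexes the
irreducible perverse coherent sheaves $IC_{O,L}$ on $\N$. Bezrukavnikov
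\cite{B1} showed that these are also indexed by the dominant weights, and so
obtained the Lusztig--Vogan bijection.

An element $x\in\g$ defines the quadratic form $(u,\xi)\mapsto\xi(xu)$ on $M$,
so we have a sheaf of Clifford algebras $\C$ on $\g$. The irreducible
perverse coherent $\C$-modules turn out to be
$$\cL_{O,L}=\bigoplus_j{\rm Im}\left(\ex^jx:\ \ex^jU\otimes IC_{O,L}\to
\ex^jU\otimes IC_{O,L}\right).$$
Koszul duality turns them into complexes on the derived stack $\mu^{-1}(0)/G$.
A theorem of Halpern-Leistner and Sam \cite{HLS}, which builds on \cite{SV1},
realizes $D^b(Coh(X))$ as a subcategory of sheaves on this stack, cut out by a
convex polytope in the space of weights. The results of \cite{B1} imply that
such a subcategory is compatible with the perverse $t$-structure. Hence it is
generated by the finitely many $\cL_{O,L}$ which it contains. Their
restrictions to $X$ are the summands of our bundle.

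That these restrictions are vector bundles without higher extensions follows
from purity of $\cL_{O,L}$ (Theorem \ref{pure}), which is the main point of
the paper. For $U=0$ purity amounts to the mixedness property discussed in the
introduction to \cite{B1}, which is known from \cite{AB}. It does not
formally imply the general case, because $\cL_{O,L}$ is usually not
semisimple as a perverse coherent sheaf. We resolve $\cL_{O,L}$ by Koszul
complexes, and recognize these as special fibers of intersection cohomology
sheaves on Beilinson--Drinfeld flag varieties of the Langlands dual group.

\medskip

Several ideas are borrowed. The estimate for the Koszul complexes
(Proposition \ref{KK}) is modelled on the purity theorem of
Cattani--Kaplan--Schmid \cite{CKS} and Kashiwara--Kawai \cite{KK}. Conditions
on the weights of fibers similar to ours define the co-$t$-structure of Achar
and Hardesty \cite{AH}. The duality between quadrics and Clifford algebras is
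as in \cite{Kap}. The passage from positivity of a grading to the Koszul
property is Kaledin's argument, see \cite{BM}, 5.5. Perverse coherent sheaves
have been combined with Koszul duality in other settings in \cite{SVV} and
\cite{CW}.

We do not compare our bundles with those obtained by quantization, nor our bar
involution with the one defined in \cite{Hi} by means of stable envelopes.

\section{Perverse coherent sheaves and weights}

All functors between derived categories are derived. Sections \ref{nota}
and \ref{windows} fix notations and restate a part of \cite{B1}; the
estimates needed later are proved in sections \ref{fibers} and \ref{monod}.

\subsection{Notations}\label{nota}
Let $T\subset G$ be a maximal torus, $\Lambda$ its character lattice, and $W$
the Weyl group. For a dominant $\lambda$ let $V_\lambda$ be the irreducible
representation, and $conv(\lambda)$ the convex hull of $W(\lambda)$.

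We let $\mult$ act on $\g$ so that linear functions have weight $2$. The word
``weight'' will refer to $\mult$, unless we say ``$T$-weight''. The twist
$\tw{w}$ raises weights by $w$. For $G\times\mult$-equivariant complexes
$\Hom^i(F,F')$ denotes the graded space of $G$-equivariant morphisms; its
component of weight $-w$ is $\Hom(F,F'[i]\tw{w})$.

A cohomology class of degree $i$ and weight $w$ is said to have {\it total
degree} $i+w$. For a complex of graded spaces $C$ we write $C\geq0$
(respectively $C\leq0$) if all its cohomology has nonnegative (nonpositive)
total degree. The functor $[n]\tw{n}$ preserves total degree.

Let $e$ be a point of a nilpotent orbit $O$, and $Z(e)$ its centralizer. The
semisimple element $h$ of an $\mathfrak{sl}_2$-triple through $e$ gives a
cocharacter $t\mapsto(t^h,t)$ of $G\times\mult$ which fixes $e$. We use it to
grade the derived fiber $F_e$ of an equivariant complex $F$ on $\g$. The
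following facts are immediate from the representation theory of
$\mathfrak{sl}_2$.
\begin{itemize}
\item[(i)] The Lie algebra of the unipotent radical of $Z(e)$ has weights
$\geq1$. So if a graded $Z(e)$-module $E$ has weights $\leq m$, then
$H^a(Z(e),E)$ has weights $\leq m-a$.
\item[(ii)] The normal space to $O$ at $e$ has negative weights.
\item[(iii)] The fiber of $\omega_O$ at $e$ is a trivial $Z(e)$-module of
weight $\dim O$.
\end{itemize}

Let $\D$ be the bounded derived category of $G\times\mult$-equivariant
coherent sheaves on $\g$ with cohomology supported on $\N$ set-theoretically.
It carries the perverse $t$-structure of middle perversity \cite{ArB}. The
core $\cP$ has finite length, and is stable under tensoring with
representations of $G$. Its irreducible objects are $IC_{O,L}\tw{w}$, where
$(O,L)\in\nildat$, $w\in\Zet$. We normalize $IC_{O,L}$ so that its restriction
to $O$ is $L[n]\tw{n}$, $n=\dim O/2$, where $L$ stands for the bundle whose
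fiber is $L$ placed in weight zero.

Set $\omega^\bu=\omega_\g[\dim\g]$, and let $\DD=R\mathcal Hom(-,\omega^\bu)$.
This functor preserves $\cP$, and $\DD(IC_{O,L})=IC_{O,L^*}$ by (iii).

The cone $\N$ is cut out by a regular sequence of invariants of weights
$\geq2$. So for complexes $F,F'$ on $\N$ there is a spectral sequence
\begin{equation}\label{Ntog}
\Hom^\bu_\N(F,F')\otimes\ex(\epsilon_1,\dots,\epsilon_r)\ \Rightarrow\
\Hom^\bu_\g(F,F'),
\end{equation}
where each $\epsilon_i$ has degree $1$ and weight $\leq-2$.

\subsection{Convex sets of weights}\label{windows}
For a dominant $\lambda$ let $A_\lambda$ be the direct image of the
corresponding line bundle under the Springer map. Set $d=\dim\N/2$. The next
statement is proved in \cite{B1} for simple groups; the reductive case follows
by passing to a finite cover.

\begin{Fact}\label{LV}
There is a bijection $\lambda\mapsto IC_\lambda$ between dominant $T$-weights
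and the objects $IC_{O,L}$, with the following properties.

a) $\Hom^\bu(V_\nu\otimes\cO,A_\lambda)=0$ unless $\lambda\in conv(\nu)$. For
$\nu=\lambda$ this space is one-dimensional.

b) $\Hom^\bu(IC_\nu,A_\lambda)=0$ unless $\lambda\in conv(\nu)$. The object
$A_\lambda[d]$ is perverse, and $\Hom^0(IC_\lambda,A_\lambda[d])\neq0$.
\end{Fact}

In view of \eqref{Ntog} these statements hold on $\g$ as well as on $\N$. We
call $\lambda$ the {\it Lusztig--Vogan weight} of $IC_\lambda\tw{w}$.

\begin{Lem}\label{convex}
Let $\Pi\subset\Lambda\otimes{\mathbb R}$ be a convex $W$-invariant set, and
$F\in\D$. All $T$-weights of the fiber $F_0$ lie in $\Pi$ iff the
Lusztig--Vogan weights of all composition factors of the perverse cohomology of
$F$ lie in $\Pi$.
\end{Lem}

\begin{proof}
We show that each condition is equivalent to the vanishing of
$\Hom^\bu(F,A_\lambda)$ for all dominant $\lambda\notin\Pi$. The minimal free
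resolution of $F$ has terms $H^i(F_0)\otimes\cO$. So each condition implies
the vanishing, by Fact \ref{LV}.

Suppose the first condition fails. Among the constituents $V_\lambda$ of $F_0$
with $\lambda\notin\Pi$ choose one with $conv(\lambda)$ maximal. By Fact
\ref{LV}(a) only the summands $V_\lambda\otimes\cO$ of the resolution
contribute to $\Hom^\bu(F,A_\lambda)$. The differentials vanish by minimality,
so this space is nonzero.

Suppose the second condition fails, and choose a composition factor
$IC_\lambda\tw{w}$ in the same way. The functor $\Hom^\bu(-,A_\lambda[d])$
kills the factors with other Lusztig--Vogan weights. On $IC_\lambda$ it
vanishes in negative degrees and does not vanish in degree zero. If $i$ is the
largest perverse degree in which a twist of $IC_\lambda$ occurs, it follows
that $\Hom^{-i}(F,A_\lambda[d])\neq0$.
\end{proof}

\subsection{Weights of fibers}\label{fibers}
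Let $\Fl$ be the affine flag variety of the Langlands dual group $\check G$
over a finite field ${\mathbb F}_q$. Let $\cP_I$ be the category of
Iwahori-equivariant $\ell$-adic perverse sheaves on
$\Fl\otimes\overline{\mathbb F}_q$; we identify $\overline{\mathbb Q}_\ell$
with $\Ce$. For a representation $V$ of $G$ we have the central sheaf
$Z_V\in\cP_I$ of \cite{G}, with the logarithm of monodromy $Z_V\to Z_V(-1)$. On
the coherent side $V\otimes\cO_\g$ has a tautological endomorphism of weight
$2$, whose value at $x\in\g$ is the action of $x$ on $V$.

\begin{Fact}[\cite{AB}, \cite{B2}; see also \cite{AR}]\label{ABfact}
There is an exact functor $\Theta$ from $\cP_I$ to the category of
$G$-equivariant perverse coherent sheaves on $\N$, such that the following
holds.

a) The target of $\Theta$ is thereby a Serre quotient of $\cP_I$, and its
bounded derived category is $D^b(Coh^G(\N))$.

b) We have functorial isomorphisms $\Theta(Z_V*F)\cong V\otimes\Theta(F)$,
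which take the logarithm of monodromy to the tautological endomorphism.

c) $\Theta$ intertwines Frobenius with dilation by $q$, compatibly with (b).
An irreducible sheaf which is pure of Frobenius weight $-w$ goes either to zero,
or to some $IC_{O,L}\tw{w}$, with the action of the dilation rescaled by a
number of absolute value one.
\end{Fact}

The normalization in (c) is the one conjectured by Ostrik \cite{O}. It is
forced by duality: the graded multiplicities of irreducible objects in $Z_V$
are symmetric about zero, both for Frobenius weights and for the self-dual
normalization of section \ref{nota}.

The weight filtration and geometric semisimplicity of pure sheaves
(\cite{BBD}, 5.3) show that $\Ext^1$ between two objects $IC_{O,L}$ has
weights $\leq-1$. Then the Yoneda group $\Ext^i$ has weights $\leq-i$. By (a)
and \eqref{Ntog} we get the known inequality (cf.\ \cite{B3}, \cite{AH})
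\begin{equation}\label{mixed}
\Hom^\bu_\g(IC_{O,L},IC_{O',L'})\leq0 .
\end{equation}

\begin{Lem}\label{locglob}
Let $Y\subset\N$ be a closed union of orbits, and let $F$ be a bounded above
complex of $G\times\mult$-equivariant coherent sheaves on $\g$. If $F_e\geq0$
for all $e\in Y$, then $\Hom^\bu(F,R\Gamma_Y\omega^\bu)\leq0$.
\end{Lem}

\begin{proof}
Filtering $Y$ by orbits we may replace it by one orbit $O$, and $\g$ by an
invariant open set in which $O$ is closed. There $R\Gamma_O\omega^\bu$ is a
shifted sheaf. It has an exhaustive filtration with quotients
$\omega_O[\dim O]\otimes\Sym^a(\nu)$, where $\nu$ is the normal bundle. Such a
quotient contributes
$$H^\bu\left(Z(e),\ F_e^*\otimes\omega_{O,e}[\dim O]\otimes\Sym^a(\nu_e)\right),$$
which is $\leq0$ by (i)--(iii).
\end{proof}

\begin{Prop}\label{pointwise}
We have $(IC_{O,L})_e\geq0$ for all $(O,L)\in\nildat$ and $e\in\N$.
\end{Prop}

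\begin{proof}
We use induction on the dimension of the orbit $O'$ of $e$. Let $Y$ be the
boundary of $O'$, and let $P=IC_{O,L}$, $P'=IC_{O',L'}$ for some $L'$. The
fibers of $P\otimes P'$ at the points of $Y$ are $\geq0$ by induction. Hence
$$\Hom^\bu(P,R\Gamma_Y\DD P')=\Hom^\bu(P\otimes P',R\Gamma_Y\omega^\bu)\leq0 .$$
Together with \eqref{mixed} this gives $\Hom^\bu_{\g\setminus Y}(P,\DD P')\leq0$.
As $L'$ is arbitrary, this means that
\begin{equation}\label{Ze}
H^\bu(Z(e),P_e^*\otimes L'')\leq0
\end{equation}
for every irreducible representation $L''$ of $Z(e)$ placed in weight zero.

Suppose that the least total degree $s$ occurring in $P_e$ is negative, and
that it occurs in $H^i(P_e)$. Then $s-i$ is the lowest weight of $H^i(P_e)$, so
there is a nonzero map of graded $Z(e)$-modules $H^i(P_e)\to L''\tw{s-i}$ for
some $L''$. Consider the spectral sequence
$H^a(Z(e),H^b(P_e)^*\otimes L'')$ converging to \eqref{Ze}. By (i) all its
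terms have total degree $\leq-s$. Our map is a class of total degree $-s$ with
$a=0$. It is not a boundary, and it is a permanent cycle because the
differentials raise total degree. This contradicts \eqref{Ze}.
\end{proof}

\subsection{Images of tautological endomorphisms}\label{monod}
Let $V_1,\dots,V_k$ be representations of $G$ placed in weight zero, and set
$$H=V_1\otimes\cdots\otimes V_k\otimes IC_{O,L}.$$
Let $x_i$ be the tautological endomorphism acting in the $i$-th factor. For
$J\subset\{1,\dots,k\}$ put $x_J=\prod_{i\in J}x_i$, and
$H_J=H/{\rm Ker}(x_J)\in\cP$. The projections $H_J\to H_{J\cup\{i\}}$ form a
commutative cube. Let $\K$ be its total complex:
$$\K=\Big(H\to\bigoplus_{|J|=1}H_J\to\bigoplus_{|J|=2}H_J\to\cdots\to
H_{\{1,\dots,k\}}\Big),$$
with $H$ in degree zero.

\begin{Prop}\label{KK}
Every composition factor of $H^j(\K)$ has the form $IC_{O',L'}\tw{w}$ with
$w\geq-j$.
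\end{Prop}

\begin{proof}
Let $P\in\cP_I$ be the irreducible sheaf of Frobenius weight zero with
$\Theta(P)=IC_{O,L}$. Set $\tilde H=Z_{V_1}*\cdots*Z_{V_k}*P$, and define a
complex $\tilde\K$ in the same way as $\K$, using the logarithms of monodromy
$n_i$ of the factors. By Fact \ref{ABfact} it suffices to show that
$H^j(\tilde\K)$ has Frobenius weights $\leq j$.

We recall the construction of central sheaves (\cite{G}; \cite{Z}, \S7;
\cite{AR}). Let $\mathcal G$ be the group scheme over ${\mathbb A}^1$ obtained
from $\check G$ by imposing Iwahori level at $0$. Its affine Grassmannian
$Gr_{\mathcal G}\to{\mathbb A}^1$ has fiber $\Fl$ over $0$, and is the constant
family with fiber $Gr_{\check G}$ elsewhere. Let $\cS_i$ be the perverse sheaf
of Frobenius weight $1$ on the latter part which comes from the Satake sheaf
of $V_i$. Let $\psi$, $\phi$ denote the $t$-exact functors of unipotent nearby
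and vanishing cycles. Then $Z_{V_i}=\psi(\cS_i)$.

Let $\tilde Y\to{\mathbb A}^k$ classify points $z_1,\dots,z_k$ together with
chains of $k+1$ successive modifications of the trivial $\mathcal G$-torsor,
made at $z_1,\dots,z_k$ and $0$. Let $Y\to{\mathbb A}^k$ classify the same
points together with a torsor trivialized away from them and from $0$. The
composition map $m:\tilde Y\to Y$ is ind-proper, and over the origin it is the
convolution map to $\Fl$. For equivariant complexes $\mathcal A_i$ on
$Gr_{\mathcal G}$ we have the twisted product
$\mathcal A_1\tbox\cdots\tbox\mathcal A_k\tbox P$ on $\tilde Y$. Locally in the
smooth topology over ${\mathbb A}^k$ it is the external product on
$Gr_{\mathcal G}^k\times\Fl$. By the K\"unneth formula and properness of $m$,
applying $\psi$ or $\phi$ with respect to $z_i$ to
$m_*(\mathcal A_1\tbox\cdots\tbox\mathcal A_k\tbox P)$ amounts to applying it
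to $\mathcal A_i$. The same holds for the extensions $\jmath_!$ and $\jmath_*$
across $z_i=0$.

Over the open set $z_1\cdots z_k\neq0$ the complex
$$\F^\circ=m_*(\cS_1\tbox\cdots\tbox\cS_k\tbox P)$$
is the external product of $P$ with the fusion product of the $\cS_i$, see
\cite{MV}. It is perverse, and pure of weight $k$. The inclusion of this open
set is affine, so the two extensions of $\F^\circ$ to $Y$,
$$\F_!=m_*(\jmath_!\cS_1\tbox\cdots\tbox\jmath_!\cS_k\tbox P),\qquad
\F_*=m_*(\jmath_*\cS_1\tbox\cdots\tbox\jmath_*\cS_k\tbox P),$$
are perverse. The image $\F$ of $\F_!\to\F_*$ is pure of weight $k$
(\cite{BBD}, 5.3.2).

For $J\subset\{1,\dots,k\}$ let $\Psi_J$ be the composition, in the order
$i=1,\dots,k$, of the functors $\phi_{z_i}$ for $i\in J$ and $\psi_{z_i}$ for
$i\notin J$. These are exact functors from perverse sheaves on $Y$ to perverse
sheaves on $\Fl$. The canonical maps $\psi\to\phi$ arrange them in a cube. In
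one variable the fiber of $\psi\to\phi$ is the $*$-restriction to the special
fiber, shifted by $[-1]$. Hence the total complex of the cube $(\Psi_J\F)$
computes the perverse cohomology of $\iota^*\F[-k]$, where $\iota:\Fl\to Y$ is
the inclusion of the fiber over the origin.

The canonical map $Z_{V_i}\to\phi(\jmath_!\cS_i)$ is an isomorphism. The
variation identifies $\phi(\jmath_*\cS_i)$ with $Z_{V_i}(-1)$, and then
$\phi(\jmath_!\cS_i)\to\phi(\jmath_*\cS_i)$ becomes $n_i$. Therefore the cube
$(\Psi_J\F_!)$ is constant with value $\tilde H$, and the map
$\Psi_J\F_!\to\Psi_J\F_*$ is $\prod_{i\in J}n_i$. By exactness
$$\Psi_J\F=\tilde H\big/{\rm Ker}\Big(\prod_{i\in J}n_i\Big),$$
and the maps in the cube are the projections. Thus
$H^j(\tilde\K)={}^pH^j(\iota^*\F[-k])$. The complex $\iota^*\F[-k]$ has
Frobenius weights $\leq0$, so its $j$-th perverse cohomology has weights
$\leq j$ (\cite{BBD}, 5.1.14 and 5.4.1).
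\end{proof}

\section{Perverse Clifford modules}

\subsection{Irreducible objects}
Let $\C$ be the $\Ce[\g]$-algebra generated by the space $M=U\oplus U^*$,
placed in weight $1$, with the relations
$$u^2=0,\qquad \xi^2=0,\qquad u\xi+\xi u=\big(x\mapsto\xi(xu)\big)
\qquad(u\in U,\ \xi\in U^*).$$
Multiplication gives an equivariant isomorphism
$\ex U\otimes\Ce[\g]\otimes\ex U^*\cong\C$. We identify left and right modules
by the anti-automorphism which fixes the generators. Then $\DD$ acts on
complexes of $\C$-modules.

Let $D^b(\C)$ be the bounded derived category of finitely generated
$G\times\mult$-equivariant $\C$-modules. Let $\D^\C$ be the full subcategory of
complexes which lie in $\D$ as complexes of $\cO_\g$-modules. It is the category
of modules over the monad $\C\otimes-$ on (the standard enhancement of) $\D$.
This monad is $t$-exact, being tensor product with the representation $\ex M$.
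So $\D^\C$ has a bounded $t$-structure for which the forgetful functor to $\D$
is $t$-exact. Its core $\cP^\C$ consists of objects of $\cP$ with an action of
$\C$; in particular it has finite length.

For an irreducible $P\in\cP$ define objects of $\cP^\C$ by
$$\Delta(P)=\C\otimes_{\Ce[\g]\otimes\bigwedge U^*}P,\qquad
\nabla(P)=\mathcal Hom_{\bigwedge U\otimes\Ce[\g]}(\C,P),$$
where $U^*$, respectively $U$, acts on $P$ by zero. Up to twists, both are
$\bigoplus_j\ex^jU\otimes P$ as objects of $\cP$. The identity of $P$ induces a
map $\Delta(P)\to\nabla(P)$. By the Clifford relations it is $\pm\ex^jx$ on the
$j$-th summand, where $x$ is the tautological endomorphism of $U\otimes\cO$.
Its image is
\begin{equation}\label{Ldef}
\cL(P)=\bigoplus_j\cL^j,\qquad
\cL^j=\big(\ex^jU\otimes P\big)\big/{\rm Ker}\big(\ex^jx\big),
\end{equation}
where $U$ has weight $1$, and acts by exterior multiplication. Note that
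$\cL^0=P$. We set $\cL_{O,L}=\cL(IC_{O,L})$. We write $\cL'(P)$ for the object
obtained by exchanging the roles of $U$ and $U^*$.

\begin{Lem}\label{irred}
a) The objects $\cL_{O,L}\tw{w}$ are irreducible and pairwise non-isomorphic,
and every irreducible object of $\cP^\C$ is one of them.

b) We have $\DD\cL(P)\cong\cL'(\DD P)$.
\end{Lem}

\begin{proof}
Since $U$ and $U^*$ act nilpotently, a nonzero object of $\cP^\C$ has nonzero
$U^*$-invariants and nonzero $U$-coinvariants. The $U^*$-invariants of
$\nabla(P)$ are $P$. So every nonzero submodule of $\nabla(P)$ contains $P$,
and hence contains $\cL(P)$. Thus $\cL(P)$ is the socle of $\nabla(P)$, it is
irreducible, and it determines $P$. If $F\in\cP^\C$ is irreducible and $P$ is an
irreducible quotient of its $U$-coinvariants, then $F$ maps nontrivially to
$\nabla(P)$, so $F\cong\cL(P)$. This proves (a).

The object $\DD\cL(P)$ is irreducible. Its $U$-invariants are dual to the
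$U$-coinvariants of $\cL(P)$, which are $P$. This gives (b).
\end{proof}

\begin{Rem}\label{spinor}
By adjunction $\ex^jU\otimes IC_{O,L}$ has no subobjects or quotients supported
on the boundary of $O$. So, as an object of $\cP$, $\cL_{O,L}$ is the minimal
extension of the bundle on $O$ with fiber $\ex(U/U^e)\otimes L$, where $U^e$ is
the kernel of $e$. The unipotent radical of $Z(e)$ usually acts nontrivially on
this fiber.
\end{Rem}

\subsection{Purity}
Fix $e\in\N$. The fiber $\C_e$ is the Clifford algebra of a quadratic form on
$M$ with radical $M^e=U^e\oplus(U^*)^e$. Since $M$ is placed in weight $1$, its
weights at $e$ are the eigenvalues of $h+1$. Therefore
\begin{equation}\label{sl2}
\text{$M^e$ has weights $\geq1$, and the weights of $U/U^e$ are symmetric
about $0$.}
\end{equation}

Choose graded complements $U_1$ to $U^e$ in $U$, and $U_2$ to $(U^*)^e$ in $U^*$.
The form pairs them perfectly, so they generate the matrix algebra
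$\End(\ex U_1)$. Hence every complex of graded $\C_e$-modules has the form
\begin{equation}\label{morita}
F=\ex U_1\otimes F^{red},
\end{equation}
where $F^{red}$ is the subcomplex killed by $U_2$. This is a Morita equivalence
between $\C_e$ and $\ex M^e$.

Up to twist there is one irreducible graded $\C_e$-module. Let $S_e$ be the twist
whose weights are symmetric about zero. By \eqref{sl2} it is $\ex U_1$. This
description shows that $S_e$ is self-dual, and does not change when $U$ and $U^*$
are exchanged. Call a complex $F$ of graded $\C_e$-modules with finite
dimensional cohomology {\it positive} if the composition factors of $H^i(F)$
are of the form $S_e\tw{w}$ with $i+w\geq0$. Equivalently, $F^{red}\geq0$.

\begin{Lem}\label{fiber}
Let $F$, $F'$ be complexes of graded $\C_e$-modules with finite dimensional
cohomology.

a) If $\Ce\otimes_{\bigwedge U}F\geq0$, then $F$ is positive.

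b) If $F$ and $F'$ are positive, then $F'\otimes_{\C_e}F\geq0$.
\end{Lem}

\begin{proof}
By \eqref{morita} we have
$\Ce\otimes_{\bigwedge U}F=\Ce\otimes_{\bigwedge U^e}F^{red}$. This space
generates the minimal free resolution of $F^{red}$ over $\ex U^e$. As $U^e$ has
positive weights, (a) follows.

In (b) we may assume that $F=F'=S_e$. Then the tensor product is
$$\Ce\otimes_{\bigwedge M^e}\Ce=\bigoplus_a\Sym^a(M^e)[a],$$
which is $\geq0$ by \eqref{sl2}.
\end{proof}

\begin{Prop}\label{positive}
The fibers of $\cL_{O,L}$ and of $\DD\cL_{O,L}$ at all points $e\in\N$ are
positive.
\end{Prop}

\begin{proof}
By Lemma \ref{irred}(b) and the symmetry between $U$ and $U^*$ it is enough to
treat $\cL_{O,L}$. By Lemma \ref{fiber}(a) we have to show that the fibers of
$$Q=\Ce\otimes_{\bigwedge U}\cL_{O,L}$$
are $\geq0$.

The constructions above are equivariant for an additional copy of $\mult$,
which scales $U$ and $U^*$ by opposite characters and acts trivially on $\g$.
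So $Q=\bigoplus_kQ_k$, where $Q_k$ has degree $k$ in $U$. The Koszul resolution
of $\Ce$ gives a finite filtration of $Q_k$ with quotients
$\Sym^{k-j}U\otimes\cL^j[k-j]$. Therefore the perverse cohomology of $Q_k[-k]$
is the cohomology of the Koszul complex
\begin{equation}\label{Kos}
\Sym^kU\otimes\cL^0\to\Sym^{k-1}U\otimes\cL^1\to\cdots\to\cL^k
\end{equation}
in $\cP$, whose first term is in degree zero.

Let $\K$ be the complex of section \ref{monod} for $V_1=\dots=V_k=U$. Since $U$
now has weight $1$, we consider $\K\tw{k}$. It is a quotient of
$(U\xrightarrow{\rm id}U)^{\otimes k}\otimes IC_{O,L}$, and the action of the
symmetric group $S_k$ descends to it. The $S_k$-invariants in
$(U\xrightarrow{\rm id}U)^{\otimes k}\otimes IC_{O,L}$ form the Koszul complex
with terms $\Sym^{k-j}U\otimes\ex^jU\otimes IC_{O,L}$. The invariants in the
kernel of the quotient map have terms $\Sym^{k-j}U\otimes{\rm Ker}(\ex^jx)$.
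Comparing with \eqref{Ldef} we see that \eqref{Kos} is the complex of invariants
in $\K\tw{k}$. In particular it is a direct summand of $\K\tw{k}$.

By Proposition \ref{KK}, $Q_k$ is thus an iterated extension of objects
$$IC_{O',L'}[k-j]\tw{k+w},\qquad w\geq-j .$$
The shift $[k-j]\tw{k+w}$ raises total degree by $w+j\geq0$. So the fibers of
$Q_k$ are $\geq0$ by Proposition \ref{pointwise}.
\end{proof}

\begin{Thm}\label{pure}
For any representation $U$ of $G$, and any $(O,L),(O',L')\in\nildat$, we have
$$\Hom_{\C}\big(\cL_{O,L},\ \cL_{O',L'}[i]\tw{w}\big)=0\quad\text{for }i>w .$$
\end{Thm}

\begin{proof}
Set $F=\DD\cL_{O',L'}\otimes_\C\cL_{O,L}$. This is a bounded above complex of
coherent sheaves, with cohomology supported on $\N$. By adjunction
$$\Hom^\bu_\C(\cL_{O,L},\cL_{O',L'})=\Hom^\bu(F,\omega^\bu)
=\Hom^\bu(F,R\Gamma_\N\omega^\bu).$$
The fiber $F_e$ is the tensor product over $\C_e$ of the fibers of the two
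factors. It is $\geq0$ by Proposition \ref{positive} and Lemma \ref{fiber}(b).
Now apply Lemma \ref{locglob}.
\end{proof}

\section{Main result}

\subsection{Koszul duality}
Let $\M$ be the derived zero fiber of $\mu$. Its ring of functions is the Koszul
algebra $K=\Ce[M]\otimes\ex\g$. Here $M^*$ has degree $0$ and weight $1$, while
$\g$ has degree $-1$ and weight $2$. Let $D^b(\M)$ be the derived category of
$G\times\mult$-equivariant dg modules over $K$ with finitely generated
cohomology. For $\F\in D^b(\M)$ we put $\F_0=\F\otimes_{\Ce[M]}\Ce$.

\begin{Lem}\label{kappa}
There is an anti-equivalence $\kappa:D^b(\C)\to D^b(\M)$ such that
\begin{equation}\label{regrade}
\Hom\big(\kappa F',\ \kappa F[j]\tw{-n}\big)=\Hom_\C\big(F,\ F'[j+n]\tw{n}\big).
\end{equation}
As a representation of $G$, the cohomology of $(\kappa F)_0$ in degree $-s$ is
dual to the part of total degree $s$ in the cohomology of $F_0$.
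\end{Lem}

\begin{proof}
The algebra $\C$ is the enveloping algebra of the Lie superalgebra
$M\oplus\g^*$, in which $M$ is odd, $\g^*$ is central, and the bracket is the
polarization of $\mu$. Take its Chevalley--Eilenberg algebra, replace the
cohomological degree by the total degree, and change the sign of the weight. The
result is $K$. We let $\kappa F$ be $R\Hom_\C(F,\Ce)$, computed without regard
to equivariance and regraded in the same way. Explicitly $\kappa F=K\otimes F^*$
with the Chevalley--Eilenberg differential, where $F^*$ is the graded dual.

This is the usual Koszul duality. It is an anti-equivalence between the derived
categories of all modules whose weights are bounded below, and whose cohomology
is finite dimensional in each weight. Indeed, $\kappa$ and its adjoint
$R\Hom_K(-,\Ce)$ exchange the free module and the trivial one, so the adjunction
maps are isomorphisms on free modules. Any module has a free resolution which is
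finite in each weight, and both functors are compatible with truncation by
weight, so the adjunction maps are always isomorphisms.

The regrading gives \eqref{regrade}. The complex
$(\kappa F)_0=\ex\g\otimes F^*$ is the regraded dual of the Koszul complex which
computes $F_0$. Finally, a graded complex over $\Ce[\g]$ or $\Ce[M]$ with weights
bounded below has finitely generated total cohomology iff its fiber at $0$ is
finite dimensional. So $\kappa$ matches $D^b(\C)$ with $D^b(\M)$.
\end{proof}

We set $\E_{O,L}=\kappa(\cL_{O,L})$.

\subsection{Tilting bundles}\label{tilt}
A character $\theta$ of $G$ is called {\it generic} if it lies on no hyperplane
spanned by $T$-weights of $M\oplus\g$. From now on we fix such a $\theta$, and
assume that $\mu^{-1}(0)^{ss}$ is nonempty and that $G$ acts on it freely. Then
the $T$-weights of $U$ span $\Lambda\otimes{\mathbb R}$, the map $\mu$ is smooth
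along $\mu^{-1}(0)^{ss}$, and $X=\mu^{-1}(0)^{ss}/G$ is smooth and projective over
the cone $\mu^{-1}(0)/\!/G$. Its symplectic form has weight $2$.

\begin{Ex}
For a quiver variety with dimension vector $(v_i)$ we have $G=\prod GL(v_i)$.
The nonzero $T$-weights of $M\oplus\g$ are of the form $\pm\varepsilon_a$ or
$\varepsilon_a-\varepsilon_b$. A hyperplane spanned by such vectors is defined by
the vanishing of a sum of coordinates. So $\theta=\prod\det_i^{\theta_i}$ is
generic if $\sum\theta_iv_i'\neq0$ for all $0<v'\leq v$, for instance if all
$\theta_i$ are positive. The action on the semistable locus is then free. Thus
our assumptions hold for every nonempty quiver variety with such a stability
condition.
\end{Ex}

For a $W$-invariant $\delta\in\Lambda\otimes{\mathbb R}$ consider the polytope
$$\Pi_\delta=\delta+\sum_\beta\left[-\tfrac12,\tfrac12\right]\beta,$$
where $\beta$ runs over the $T$-weights of $U$, counted with multiplicity. We
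call $\delta$ generic if the boundary of $\Pi_\delta$ does not meet $\Lambda$. A
general real multiple of $\theta$ has this property.

\begin{Fact}[\cite{HLS}, Theorem 3.2 and \S5]\label{magic}
Let $\delta$ be generic, and let $\W_\delta\subset D^b(\M)$ be the full
subcategory of objects $\F$ such that the $T$-weights of $\F_0$ lie in
$\Pi_\delta$. Restriction to the semistable locus is an equivalence
$\W_\delta\to D^b(Coh^\mult(X))$.
\end{Fact}

In \cite{HLS} this is obtained from the window theorem for the representation
$M\oplus\g$, whose polytope is $\Pi_\delta$. One passes to matrix factorizations
of the function $(m,x)\mapsto\mu(m)(x)$, which describe sheaves on $\M$ by
\cite{I}. The subcategory and the restriction functor are compatible with
dilations, so the statement holds $\mult$-equivariantly.

Let $\nildat_\delta\subset\nildat$ consist of the pairs $(O,L)$ such that the
Lusztig--Vogan weights of all composition factors of \eqref{Ldef}, for
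$P=IC_{O,L}$, lie in $\Pi_\delta$. This set is finite, since $IC_{O,L}$ is one of
those factors.

\begin{Thm}\label{main}
Let $\delta$ be generic.

a) For $(O,L)\in\nildat_\delta$ the restriction of $\E_{O,L}$ to $X$ is an
indecomposable $\mult$-equivariant vector bundle. The direct sum $\E$ of these
bundles is tilting.

b) The graded algebra $A=\End_X(\E)$ is Koszul, and $A_0$ is a product of copies
of $\Ce$ indexed by $\nildat_\delta$. The algebra $A$ does not depend on
$\theta$, and
$$D^b(Coh(X))\cong D^b(\text{mod-}A).$$
\end{Thm}

\begin{proof}
Let $\D_\delta\subset D^b(\C)$ consist of the objects $F$ such that the
$T$-weights of $F_0$ lie in $\Pi_\delta$. We have $-\Pi_\delta=\Pi_{-\delta}$. So
by Lemma \ref{kappa} and Fact \ref{magic} the functor $F\mapsto\kappa F|_X$ is an
anti-equivalence between $\D_\delta$ and $D^b(Coh^\mult(X))$.

\smallskip
{\it Generation.} Let $F\in\D_\delta$, and let $f\in\Ce[\g]^G$ be homogeneous of
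weight $m>0$. By \eqref{regrade} the endomorphism $f^r$ of $F$ corresponds to a
self-extension of $\kappa F|_X$ of degree $rm$. Since $X$ is smooth, it vanishes
for large $r$. Hence $F$ is supported on $\N$, that is, $\D_\delta\subset\D^\C$.

By Lemma \ref{convex} an object of $\D^\C$ lies in $\D_\delta$ iff all composition
factors of its perverse cohomology do. By Lemma \ref{irred} the irreducible
objects in $\D_\delta$ are the twists of $\cL_{O,L}$, $(O,L)\in\nildat_\delta$.
Thus the twists of the corresponding $\E_{O,L}|_X$ generate $D^b(Coh^\mult(X))$
as a triangulated category. This category contains the powers of an ample line
bundle, so $\E$ generates the derived category of $X$.

\smallskip
{\it Local freeness.} For $e=0$ we have $S_e=\Ce$. So Proposition \ref{positive}
says that $(\cL_{O,L})_0\geq0$, and that
$$(\DD\cL_{O,L})_0=(\cL_{O,L})_0^*\,[\dim\g]\tw{2\dim\g}\ \geq\ 0 .$$
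Hence the total degrees of $(\cL_{O,L})_0$ lie between $0$ and $\dim\g$. By Lemma
\ref{kappa} the minimal free resolution of $\E_{O,L}$ over $\Ce[M]$ lies in degrees
from $-\dim\g$ to $0$.

Now $\mu^{-1}(0)^{ss}$ is smooth of codimension $\dim\g$ in $M$. Suppose that the
derived fiber of a complex at a point of this subvariety has lowest degree $a$
and highest degree $b$. Then the fiber of its direct image to $M$ has lowest
degree $a-\dim\g$ and highest degree $b$. For $\E_{O,L}$ this forces $a=b=0$. So
$\E_{O,L}|_X$ is a vector bundle.

\smallskip
{\it Extensions.} Let $\cL$ be the sum of $\cL_{O,L}$ over $\nildat_\delta$. By
\eqref{regrade} the component of weight $n$ in $\Ext^j_X(\E,\E)$ is
$$\Hom_\C\big(\cL,\ \cL[j+n]\tw{n}\big).$$
For $j>0$ it vanishes by Theorem \ref{pure}. So $\E$ is tilting, and
$R\Hom(\E,-)$ gives the derived equivalence in (b). For $j=0$ we get
$$A_n=\Hom_\C\big(\cL,\ \cL[n]\tw{n}\big),$$
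which does not involve $\theta$. Since $\cL$ is a sum of pairwise non-isomorphic
irreducible objects in the core of a $t$-structure, $A_n=0$ for $n<0$, and $A_0$
is as stated. In particular the bundles $\E_{O,L}|_X$ are indecomposable.

\smallskip
{\it The Koszul property.} Let $S$, $S'$ be irreducible $A_0$-modules, viewed as
graded $A$-modules of weight zero. The $j$-th term of the minimal projective
resolution of $S$ is generated in weights $\geq j$. So $\Ext^j_A(S,S')$ has weights
$\leq-j$.

The complexes on $X$ which correspond to $S$ and $S'$ are supported on the fiber
over the vertex of $\mu^{-1}(0)/\!/G$, which is projective. Put $r=\dim X$. The top
power of the symplectic form gives $\omega_X\cong\cO_X\tw{r}$, so by Serre duality
$$\Ext^j_A(S,S')^*\cong\Ext^{r-j}_A(S',S)\tw{r}.$$
The right-hand side has weights $\leq j$. Hence $\Ext^j_A(S,S')$ is concentrated in
weight $-j$, which means that $A$ is Koszul.
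\end{proof}

\begin{Ex}
Let $G=GL(2)$ and $U=(\Ce^2)^{\oplus n}$, $n\geq2$, so that $X=T^*Gr(2,n)$. Choose
$\delta$ with $\Pi_\delta\cap\Lambda=\{0,\dots,n-1\}^2$.

For the zero orbit $\cL_{0,L}=IC_{0,L}$. If $L$ has highest weight $(a,b)$, then the
Lusztig--Vogan weight is $(a+1,b-1)$. So this orbit contributes the pairs with
$1\leq b\leq a\leq n-2$, and the corresponding bundles on $X$ are associated with
irreducible representations of $G$.

For the regular orbit $O$ the representation $L$ is a power $\chi^m$ of the
tautological character of the center. Its Lusztig--Vogan weight is
$(\lceil m/2\rceil,\lfloor m/2\rfloor)$. By Remark \ref{spinor}
$$\cL_{O,\chi^m}=\bigoplus_{j=0}^n\ex^j\Ce^n\otimes IC_{O,\chi^{m+j}},$$
so this orbit contributes the values $0\leq m\leq n-2$. Altogether we get
$\binom{n-1}2+(n-1)=\binom n2$ summands, which is the rank of $K^0(X)$.
\end{Ex}

\subsection{The canonical basis}
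Let $\sigma$ be a Chevalley involution of $G$. An isomorphism $\sigma^*U\cong U^*$
extends $\sigma$ to an automorphism of $\C$ which exchanges $U$ and $U^*$. The
functor $\sigma^*\DD$ does not change the set of $T$-weights of the fiber at $0$.
So it preserves $\D_\delta$, and defines an anti-autoequivalence of
$D^b(Coh^\mult(X))$. Let $b\mapsto\bar b$ be the induced map on $K^\mult(X)$. It is
antilinear over $\Zet[v,v^{-1}]$, where $v$ acts by $\tw{1}$. We also have the Euler
form
$$(\F,\F')=\sum_{j,n}(-1)^jv^n\dim\Ext^j_X(\F,\F')_n\ \in\ \Zet((v)).$$

\begin{Cor}
a) The classes $[\E_{O,L}]$, $(O,L)\in\nildat_\delta$, form a basis of
$K^\mult(X)$ over $\Zet[v,v^{-1}]$. The matrix of the Euler form in this basis has
entries in $\Zet_{\geq0}[[v]]$, and is the identity matrix modulo $v$.

b) An element $b\in K^\mult(X)$ satisfies $\bar b=b$ and $(b,b)\in1+v\Zet[[v]]$ iff
$b=\pm[\E_{O,L}]$ for some $(O,L)\in\nildat_\delta$.
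\end{Cor}

\begin{proof}
Part (a) is immediate from Theorem \ref{main}.

The functor $\sigma^*\DD$ permutes the objects $IC_{O,L}$, and by Lemma \ref{convex}
it preserves their Lusztig--Vogan weights. So it fixes each of them. By Lemma
\ref{irred}(b) it then fixes each $\cL_{O,L}$, and the basis consists of
bar-invariant elements. If $b\neq0$ is bar-invariant, its coordinates are symmetric
Laurent polynomials. Let $v^{-m}$ be the lowest power occurring in them. By (a) the
series $(b,b)$ begins with $cv^{-2m}$, where $c$ is the sum of the squares of the
coefficients of $v^{-m}$. Thus $(b,b)\in1+v\Zet[[v]]$ iff $m=0$ and $c=1$.
\end{proof}

\end{document}
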